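\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[lem]{Remark}
\newcommand{\C}{\mathbb C}
\newcommand{\ii}{\mathfrak i}
\newcommand{\vs}{\varsigma}
\newcommand{\DP}{\mathrm{DP}}
\newcommand{\K}{\mathcal K}
\newcommand{\Sol}{\mathcal S}
\newcommand{\Z}{\mathcal Z}
\newcommand{\U}{\mathcal U}
\newcommand{\cL}{\mathcal L}
\newcommand{\T}{\mathcal T}
\newcommand{\M}{\mathfrak M}
\newcommand{\fus}{\mathfrak f}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\W}{\mathsf W}
\newcommand{\LP}{\mathsf P}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\re}{\operatorname{Re}}

\title[Fused conformal blocks and $q$-combinatorics]{Fused conformal blocks, $q$-combinatorics,\\ and completeness for the BPZ equations}
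\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We extend the $q$-analogue of Fomin's formulas, due to Karrila, Kyt\"ol\"a and Peltola, to arbitrary conformal weights in the first row of the Kac table. We first find the dimension of the space of M\"obius covariant solutions of the corresponding higher order BPZ equations, for every $\kappa\neq0$ and with no growth assumption. It is the number of valenced link patterns, plus an explicit Verlinde number which vanishes unless $\kappa\in\{6,8,10,\ldots\}$. We then show that the fused multiple SLE pure partition functions form a basis, positive for all $\kappa\in(0,8)$. Finally, we give the change of basis to conformal blocks and describe its poles at rational $\kappa$.
\end{abstract}

\maketitle

\section{Introduction}

Correlation functions of degenerate fields in conformal field theory obey linear partial differential equations \cite{BPZ}. This article concerns the equations for fields in the first row of the Kac table, and two bases of their solution space.

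In terms of the SLE parameter $\kappa$, the central charge is $c=(3\kappa-8)(6-\kappa)/2\kappa$ and the first row weights are
\[
h(s)=h_{1,s+1}=\frac{s(s+2)}{\kappa}-\frac s2,\qquad s=0,1,2,\ldots
\]
We call $s$ the \emph{valence} of the field. A list of valences $\vs=(s_1,\ldots,s_n)$ determines $n$ equations of orders $s_j+1$, and we write $\Sol_\vs$ for the space of their M\"obius covariant solutions.

The starting point is the main theorem of Karrila, Kyt\"ol\"a and Peltola \cite[Theorem~1]{KKP}. It treats unit valences, irrational $\kappa\in(0,8)$, and solutions of at most power law growth. In that setting the conformal block functions $\U_\alpha$ and the multiple SLE pure partition functions $\Z_\alpha$ are two bases indexed by Dyck paths, and they are related by a matrix $\M$ of weighted Dyck tilings. We remove the restrictions on the valences and on the growth, and we consider all $\kappa>0$.

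The first result, Theorem~\ref{thm:dim} in Section~\ref{sec:space}, gives $\dim\Sol_\vs$ for all valences and all $\kappa\in\C\setminus\{0\}$. The answer is the number of valenced link patterns, apart from an explicit correction at $\kappa=6,8,10,\ldots$. In particular, there is no correction when $\kappa\in(0,8)$ and the total valence is even.

The other results are in Section~\ref{sec:change}. For total valence $2N$ and $\kappa\notin\{8,12,\ldots,4N+4\}$, Theorem~\ref{thm:pure} constructs a basis $(\Z^\vs_\alpha)$ of fused pure partition functions. These are strictly positive for all $\kappa\in(0,8)$, rational or not. Theorem~\ref{thm:change} constructs the conformal block functions $\U^\vs_\alpha$ for all irrational $\kappa>0$ and gives the change of basis in both directions. Theorem~\ref{thm:poles} describes their poles at rational $\kappa$. For unit valences the order of the pole is the number of certain excursions of the Dyck path. For general valences we only express it through an explicit matrix, and do not obtain a closed form.

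The closest earlier work is the following. For unit valences, Flores and Kleban \cite{FK} proved the Catalan dimension formula for $\kappa\in(0,8)$ under a growth bound. Chen, Huang and Wu \cite{CHW} recently removed this bound, settled $\kappa=8$, and decomposed the translation invariant solutions whenever their scaling exponents are distinct. They use a first order system and an $\mathfrak{sl}_2$ count, and Lemma~\ref{lem:system} below is a higher order version of that idea. The functions $\Z_\alpha$ with $\kappa\in(0,8)$ are studied in \cite{KP16,FLPW}. For higher valences and irrational $\kappa$, solutions were constructed and fused in \cite{Dub,KP20,Pel}, and conformal blocks were treated algebraically in \cite{FP,KK}. Explicit fused solutions are known at $\kappa=4$ \cite{LPR,KPS} and at $\kappa=2$ \cite{KLPR}. We know of no earlier proof that such solutions exhaust $\Sol_\vs$ for general valences.

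Our main tool is a fusion map which is bijective for every $\kappa>0$, including the rational values where Frobenius expansions resonate. It is constructed in Section~\ref{sec:fusion} by means of Dunkl operators. The exceptional values of $\kappa$ are treated in Section~\ref{sec:exceptional}.

\section{Combinatorial preliminaries}\label{sec:comb}

This section introduces the change of basis matrices. Throughout the article,
\[
k=\frac4\kappa,\qquad q=e^{\ii\pi k},\qquad [m]=\frac{q^m-q^{-m}}{q-q^{-1}},\qquad w(m)=\frac{[m]}{[m+1]} .
\]

\subsection{Dyck paths and the weighted incidence matrix}

Let $\DP_N$ be the set of Dyck paths $\alpha=(\alpha(0),\ldots,\alpha(2N))$. Step $a$ of $\alpha$ leads from $\alpha(a-1)$ to $\alpha(a)$. At a position $0<j<2N$ the path has an \emph{up-wedge} (a local maximum), a \emph{down-wedge} (a local minimum), or a \emph{slope}. When it has a wedge at $j$, we write $\hat\alpha$ for the path with steps $j$ and $j+1$ deleted.

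Matching the up and down steps of $\beta\in\DP_N$ like parentheses gives its \emph{links} $(a,b)$, $a<b$. Put $\M_{\alpha,\beta}=0$ unless steps $a$ and $b$ of $\alpha$ have opposite directions for every link $(a,b)$ of $\beta$. If they do, call a link \emph{reversed} when step $a$ of $\alpha$ goes down, and put
\begin{equation}\label{eq:M}
\M_{\alpha,\beta}=\prod_{(a,b)\text{ reversed}}\big(-w(\alpha(a-1))\big).
\end{equation}
When $\beta$ has an up-wedge at $j$, this gives the recursion
\begin{equation}\label{eq:Mrec}
\M_{\alpha,\beta}=\begin{cases}0&\text{if $\alpha$ has a slope at $j$,}\\
\M_{\hat\alpha,\hat\beta}&\text{if $\alpha$ has an up-wedge at $j$,}\\
-w(\alpha(j-1))\,\M_{\hat\alpha,\hat\beta}&\text{if $\alpha$ has a down-wedge at $j$.}\end{cases}
\end{equation}
This recursion characterizes the matrix $\M$ of \cite{KKP}, so the two matrices agree.

Write $\alpha\preceq\beta$ if $\alpha\le\beta$ pointwise. The region $\alpha/\beta$ between the paths is then a union of tilted square boxes, and the height of a box is that of its center. A \emph{Dyck tile} $\tau$ is a ribbon of boxes whose centers form a translated Dyck path. Its height $h_\tau$ is that of its leftmost box. A tiling by Dyck tiles is \emph{cover-inclusive} if, whenever one tile lies above another, the horizontal extent of the upper tile is contained in that of the lower one.

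\begin{prop}\label{prop:inverse}
The matrix $\M$ is unitriangular with respect to $\preceq$. For $\alpha\preceq\beta$ we have
\begin{equation}\label{eq:Minv}
\M^{-1}_{\alpha,\beta}=\sum_T\prod_{\tau\in T}w(h_\tau),
\end{equation}
where $T$ runs over the cover-inclusive Dyck tilings of $\alpha/\beta$.
\end{prop}
\begin{proof}
See \cite[Theorem~2.9]{KKP20}, which builds on \cite{KW,SZ}.
\end{proof}

\subsection{Valences}

Let $\vs=(s_1,\ldots,s_n)$, $t_j=s_1+\cdots+s_j$ and $|\vs|=t_n$. The indices $t_{j-1}+1,\ldots,t_j$ form the $j$th \emph{group}. An index $i$ is \emph{inner} if $i$ and $i+1$ are in the same group. Let $\DP_\vs$ be the set of Dyck paths of $|\vs|$ steps with no up-wedge at an inner index. These are the valenced link patterns: no link joins a group to itself.

A path $\alpha\in\DP_\vs$ first descends and then ascends within each group, so it is determined by the heights $\sigma_j=\alpha(t_j)$. The possible sequences are those with $\sigma_0=\sigma_n=0$ and
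\begin{equation}\label{eq:CG}
|\sigma_j-\sigma_{j-1}|\le s_j\le\sigma_{j-1}+\sigma_j,\qquad \sigma_{j-1}+\sigma_j+s_j\ \text{even}.
\end{equation}
Let $m_\lambda(\vs)$ be the multiplicity of the highest weight $\lambda$ in the $\mathfrak{sl}_2$-module $\bigotimes_j\C^{s_j+1}$, and let $\mu(\vs)=\sum_\lambda m_\lambda(\vs)$. By the Clebsch--Gordan rule, $\#\DP_\vs=m_0(\vs)$ and $\#\DP_{(\vs,\lambda)}=m_\lambda(\vs)$.

A sequence \eqref{eq:CG}, or the corresponding path, is \emph{$p$-admissible} if $\sigma_{j-1}+\sigma_j+s_j\le 2p-4$ for all $j$. The number $v_p(\vs)$ of such sequences is the \emph{Verlinde number}. It vanishes if some $s_j>p-2$. Zero valences are allowed in this definition.

For $|\vs|=2N$, $\alpha\in\DP_\vs$ and $\beta\in\DP_N$, write $\beta\sim\alpha$ if $\beta(t_j)=\alpha(t_j)$ for all $j$. Then $\alpha\preceq\beta$, and we let $\Pi_{\alpha,\beta}$ be the product of $w(\text{height})$ over all boxes of $\alpha/\beta$. The \emph{fused matrix} is
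\begin{equation}\label{eq:Mfused}
\M^\vs_{\alpha,\gamma}=\sum_{\beta\sim\alpha}\Pi_{\alpha,\beta}\,\M_{\beta,\gamma},\qquad\alpha,\gamma\in\DP_\vs .
\end{equation}
It is unitriangular, and it equals $\M$ for unit valences. For example, with paths ordered by $\sigma_2=0,2,4$,
\[
\M^{(2,2,2,2)}=\begin{pmatrix}1&-1/[2]&1/[3]\\0&1&-[2]^2/[4]\\0&0&1\end{pmatrix}.
\]

\subsection{Poles at roots of unity}

Let $k_0>0$ be rational with denominator $p\ge2$. As a function of $k$, the number $[m]$ vanishes at $k_0$ exactly when $p$ divides $m$, and for $m>0$ the zero is simple. Integers congruent to $-1$ modulo $p$ are called \emph{walls}. A \emph{dip} of $\alpha$ is an interval $[i,j]$, $i<j$, such that $\alpha(i)=\alpha(j)$ is a wall and $\alpha(i)-p<\alpha(t)<\alpha(i)$ for $i<t<j$.

\begin{lem}\label{lem:dips}
The largest order of a pole at $k_0$ among the entries $\M_{\alpha,\beta}$, $\beta\in\DP_N$, is the number of dips of $\alpha$.
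\end{lem}
\begin{proof}
In \eqref{eq:M}, a reversed link $(a,b)$ contributes a simple pole if $\alpha(a-1)$ is a wall, a simple zero if $\alpha(a)$ is a wall, and a finite non-zero factor otherwise. The steps between $a$ and $b$ are matched among themselves, so $\alpha(b)=\alpha(a-1)$.

Suppose that $(a,b)$ contributes a pole, and let $c\in[a,b]$ be the first time at which $\alpha$ is again on a wall. If $\alpha(c)=\alpha(a-1)$, then $[a-1,c]$ is a dip. Otherwise $a<c<b$ and step $c$ goes down. Its partner lies between $a$ and $b$, and is an up step starting at height $\alpha(c)$. By the choice of $c$, the partner comes after $c$. So $c$ opens a reversed link which contributes a zero. The map $a\mapsto c$ is injective, which proves the upper bound.

For equality, note that each dip is an inverted Dyck path. Match its steps accordingly. This produces one pole and no zero. Deleting all dips leaves a Dyck path, whose steps we match in the ordinary way, with no reversed link.
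\end{proof}

\section{The solution space}\label{sec:space}

Here we state the dimension formula and reduce the equations to a first order system.

\subsection{The equations and the dimension formula}

Fix positive valences $\vs$. We consider smooth complex functions of $x_1<\cdots<x_n$. For a function $v$ of one variable, let
\[
L_v=\sum_{i}\big(v(x_i)\partial_i+h(s_i)v'(x_i)\big).
\]
For fixed $j$, put $\cL_{-1}=\partial_j$. For $m\geq 2$, let $\cL_{-m}$ be $-L_v$ with $v(x)=(x-x_j)^{1-m}$ and with the term $i=j$ omitted. With $d=s_j+1$, the Benoit--Saint-Aubin operator \cite{BSA} is
\begin{equation}\label{eq:BSA}
\mathcal D_j=\sum_{r=1}^{d}\ \sum_{\substack{n_1,\ldots,n_r\ge1\\ n_1+\cdots+n_r=d}}
\frac{(-k)^{d-r}\,(d-1)!^2}{\prod_{i=1}^{r-1}(n_1+\cdots+n_i)(n_{i+1}+\cdots+n_r)}\,\cL_{-n_1}\cdots\cL_{-n_r}.
\end{equation}
For $s_j=1$ this is the usual second order operator $\partial_j^2-k\cL_{-2}$.

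Let $\K_\vs$ be the space of translation invariant $F$ with $\mathcal D_jF=0$ for all $j$. Let $\Sol_\vs\subset\K_\vs$ consist of those $F$ for which
\[
F(x_1,\ldots,x_n)=\prod_i\varphi'(x_i)^{h(s_i)}\,F(\varphi(x_1),\ldots,\varphi(x_n))
\]
whenever $\varphi$ is a M\"obius map of the upper half-plane preserving the order of the points. Equivalently, $F$ is killed by the two operators
\[
E=L_x,\qquad Q=L_{x^2}.
\]
By homogeneity, $E$ acts on $\K_\vs$. For $n$ unit valences we write $\K_n$ and $\Sol_n$, and we set $\K_0=\Sol_0=\C$.

\begin{thm}\label{thm:dim}
For all valences $\vs$ and all $\kappa\in\C\setminus\{0\}$, we have $\dim\Sol_\vs=\#\DP_\vs+\delta$, where
\[
\delta=\begin{cases}
v_p(s_1,\ldots,s_n,p-2)&\text{if $\kappa=2p$ with $p\ge3$ an odd integer,}\\[2pt]
\displaystyle\sum_{j:\,s_j\le 2p-2}v_p(s_1,\ldots,s_{j-1},2p-2-s_j,s_{j+1},\ldots,s_n)&\text{if $\kappa=4p$ with $p\ge2$ an integer,}\\
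0&\text{otherwise.}
\end{cases}
\]
Moreover, each $F\in\Sol_\vs$ satisfies $|F|\le C\prod_{i<j}\max\big((x_j-x_i)^{r},(x_j-x_i)^{-r}\big)$ for some $C,r>0$.
\end{thm}

\begin{rem}
The first correction vanishes when $|\vs|$ is even. The second vanishes unless one valence lies in $[p,2p-2]$ and all the others are at most $p-2$. Thus $\dim\Sol_{2N}$ is the Catalan number for every $\kappa\neq0$. The corrections do occur. At $\kappa=6$ the constants belong to $\Sol_n$ also for odd $n$. At $\kappa=12$ we have $(x_2-x_1)^{1/2}\in\Sol_{(3,1)}$, although $\DP_{(3,1)}$ is empty.
\end{rem}

The proof occupies Sections~\ref{sub:system}, \ref{sec:fusion} and~\ref{sec:exceptional}.

\subsection{A first order system}\label{sub:system}

\begin{lem}\label{lem:system}
There is a set $B\ni0$ of $\mu(\vs)$ multi-indices such that, for every multi-index $\mathbf a$ and every $F\in\K_\vs$,
\begin{equation}\label{eq:reduce}
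\partial^{\mathbf a}F=\sum_{\mathbf b\in B}c_{\mathbf a\mathbf b}\,\partial^{\mathbf b}F .
\end{equation}
Here $c_{\mathbf a\mathbf b}$ is independent of $F$, polynomial in $k$, and a homogeneous polynomial of degree $|\mathbf a|-|\mathbf b|$ in the quantities $1/(x_i-x_j)$.
\end{lem}
\begin{proof}
The ring $\C[\zeta_1,\ldots,\zeta_n]/(\zeta_j^{s_j+1})$ is the $\mathfrak{sl}_2$-module $\bigotimes_j\C^{s_j+1}$, with lowering operator $\sum_j\zeta_j$. The cokernel of this operator has one dimension for each irreducible summand. Choose monomials $\zeta^{\mathbf b}$, $\mathbf b\in B$, forming a basis of the cokernel. Then $\partial^{\mathbf a}$ is a combination of the $\partial^{\mathbf b}$ with $|\mathbf b|=|\mathbf a|$, and of constant coefficient multiples of $\sum_j\partial_j$ and of the $\partial_j^{s_j+1}$. Now $\sum_j\partial_jF=0$, and $\mathcal D_j-\partial_j^{s_j+1}$ has order at most $s_j$, with coefficients of the stated type. Induction on $|\mathbf a|$ finishes the proof.
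\end{proof}

The vector $(\partial^{\mathbf b}F)_{\mathbf b\in B}$ therefore solves a closed linear first order system. Hence $\dim\K_\vs\le\mu(\vs)$, and $F$ continues analytically along every path of distinct complex points.

For $n\geq2$, put $\rho=\min_{i\ne j}|x_i-x_j|$ and $\|F\|=\sum_{\mathbf b\in B}\rho^{|\mathbf b|}|\partial^{\mathbf b}F|$. By \eqref{eq:reduce} and Gr\"onwall's inequality, a non-zero solution satisfies
\begin{equation}\label{eq:gronwall}
\Big|\log\|F\|(x)-\log\|F\|(x')\Big|\le C\int_{x'}^x\frac{|dx|}{\rho}
\end{equation}
along any path, with $C$ locally bounded in $k$. So when points collide, $\|F\|$ is bounded both above and below by powers of their distance.

This also gives the growth bound of Theorem~\ref{thm:dim}. Replace every gap $g=x_{i+1}-x_i$ by $\max(g,t)$, let $t$ increase from the smallest gap to the largest, and then dilate to unit gaps. The integral in \eqref{eq:gronwall} along this path is at most a constant times $\sum_g|\log g|$.

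\section{Collision limits and fusion}\label{sec:fusion}

In this section we compare $\K_\vs$ with the space $\K_{|\vs|}$ for unit valences. Unless stated otherwise, $\re k>0$.

Let $y_1,\ldots,y_s$ be consecutive variables of valence one. Put $\Delta=\prod_{a<b}(y_b-y_a)$ and $F=\Delta^{k/2}G$. The function $\Delta^{k/2}$ belongs to $\K_s$, as one checks from $h(1)=3k/4-1/2$ and the identity $\sum_{\mathrm{cyclic}}(y_a-y_b)^{-1}(y_a-y_c)^{-1}=0$. The equation at $y_a$ therefore becomes
\begin{equation}\label{eq:G}
\partial_a^2G+k\sum_{b\ne a}\frac{\partial_aG-\partial_bG}{y_a-y_b}=k\,\T(y_a)G,\qquad
\T(y)=-\sum_i\Big(\frac{\partial_i}{x_i-y}-\frac{h(s_i)}{(x_i-y)^2}\Big),
\end{equation}
where $i$ runs over the remaining variables. The part of $L_v$ involving the $y_a$ acts on $G$ as
\begin{equation}\label{eq:LvG}
\sum_a\big(v(y_a)\partial_a+h(1)v'(y_a)\big)+\frac k2\sum_{a<b}\frac{v(y_a)-v(y_b)}{y_a-y_b}.
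\end{equation}

\subsection{Collision of two points}

For $F\in\K_n$, write $x_j=\xi-y/2$, $x_{j+1}=\xi+y/2$ and $G=y^{-k/2}F$. Let $b_jF$ be the analytic continuation of $F$ along $y\mapsto e^{\ii\pi}y$. The equations are symmetric in the points, so $b_jF\in\K_n$. Put $A=e^{\ii\pi k/2}$.

\begin{lem}\label{lem:flux}
The limit
\[
\Lambda_jF=\lim_{y\to0}y^{2k}\partial_yG
\]
exists, is independent of $\xi$, and belongs to $\K_{n-2}$. It is holomorphic in $k$ if $F$ is. Moreover:
\begin{enumerate}
\item[(a)] $\Lambda_jL_v=L_v\Lambda_j$ for polynomial $v$, and $\Lambda_jb_j=-A^{-3}\Lambda_j$.
\item[(b)] $\Lambda_jF=0$ if and only if $G$ extends to an even holomorphic function of $y$ near $0$. In that case $b_jF=AF$.
\item[(c)] If $\re k>1/2$, then $\lim_{y\to0}y^{2h(1)}F=\Lambda_jF/(1-2k)$.
\end{enumerate}
\end{lem}
\begin{proof}
The sum and the difference of the two equations \eqref{eq:G} are
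\begin{equation}\label{eq:two}
\partial_y(y^{2k}\partial_yG)=y^{2k}\mathcal RG,\qquad
\partial_\xi\partial_yG=\tfrac k2\big(\T(x_{j+1})-\T(x_j)\big)G,
\end{equation}
where $\mathcal R=\frac k2(\T(x_j)+\T(x_{j+1}))-\frac14\partial_\xi^2$. The operator $\mathcal R$ contains no $y$-derivative and is holomorphic at $y=0$. All estimates below hold for bounded $\arg y$, locally uniformly for complex values of $k$ and of the other variables. By Cauchy's inequalities, any such bound on $G$ also holds for $\mathcal RG$.

By \eqref{eq:gronwall}, $G=O(|y|^\gamma)$ for some real $\gamma$. Integrating the first equation in \eqref{eq:two} twice improves this to $O(1+|y|^{1-2\re k-\eta}+|y|^{\gamma+2-\eta})$, for any $\eta>0$. After finitely many repetitions, $y^{2k}G=O(|y|^{\eta})$ for some $\eta>0$. The same equation now shows that $\Phi=y^{2k}\partial_yG$ converges, locally uniformly and independently of $\arg y$, and that $y\partial_y\Phi\to0$. The second equation gives $\partial_\xi\Phi\to0$.

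Let $v$ be holomorphic near $\xi$, and apply $y^{2k}\partial_y$ to \eqref{eq:LvG} acting on $G$. Terms in which $\partial_y$ falls on a coefficient tend to zero. Since $y^{2k}\partial_y(y\partial_yG)=(1-2k)\Phi+y\partial_y\Phi$, the remaining terms tend to
\[
\big(1-2k+2h(1)+k/2\big)\,v'(\xi)\,\Lambda_jF=0 .
\]
Polynomial $v$ gives the first claim in (a), and $v(x)=1/(x-x_i)$ gives $\Lambda_jF\in\K_{n-2}$. The function $G$ attached to $b_jF$ is $A\,G(e^{\ii\pi}y)$, which gives the second claim in (a). Part (c) follows by integrating $\partial_yG=y^{-2k}\Phi$.

For (b), suppose that $\Lambda_jF=0$. Then $\Phi=\int_0^yt^{2k}\mathcal RG\,dt$, so a bound $G=O(|y|^\gamma)$ with $\gamma>-2\re k$ implies $\partial_yG=O(|y|^{\gamma+1})$. By iteration, $G$ has a finite limit at $y=0$, independent of $\arg y$. The difference $G(e^{\ii\pi}y)-G(y)$ is attached to the solution $A^{-1}b_jF-F\in\ker\Lambda_j$, and it tends to zero. For this difference, the same implication improves $O(|y|^\gamma)$ to $O(|y|^{\gamma+2})$ for all $\gamma\geq0$. So it vanishes to infinite order, together with its derivatives. By the lower bound in \eqref{eq:gronwall} it is zero. Thus $G$ is even and bounded, hence holomorphic. The converse is clear.
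\end{proof}

\subsection{The fusion map}

Let $\K_\vs^\reg\subset\K_{|\vs|}$ be the common kernel of the $\Lambda_i$ with $i$ inner. Let $\Delta_J$ be the product $\Delta$ formed from the variables of a group $J$.

\begin{prop}\label{prop:fusion}
For $F\in\K_\vs^\reg$, the function $G=F\prod_J\Delta_J^{-k/2}$ extends to a holomorphic function, symmetric in each group, near the configurations where each group has collapsed to a point. Its restriction $\fus F$ to these configurations belongs to $\K_\vs$. The map $\fus$ is injective, commutes with $L_v$ for polynomial $v$, and preserves holomorphic dependence on $k$.
\end{prop}
\begin{proof}
\emph{Extension.} Confine the groups to disjoint discs. By Lemma~\ref{lem:flux}(b), $G$ is invariant under the half-twists which generate the braid group of each disc. So it is single-valued and symmetric. It extends across an open piece of each hyperplane on which two variables of a group coincide. By Hartogs' theorem it extends to the whole polydisc. Cauchy's formula, on a torus avoiding these hyperplanes, gives the claim about $k$.

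We may now collapse one group $y_1,\ldots,y_s$ at a time, allowing the other points to have any valences. From here on, $G=\Delta^{-k/2}F$. On the diagonal $y_1=\cdots=y_s=\xi$, the operator \eqref{eq:LvG} restricts to $v(\xi)\partial_\xi+h(s)v'(\xi)$, because
\begin{equation}\label{eq:hs}
h(s)=s\,h(1)+k\,s(s-1)/4 .
\end{equation}
Hence restriction commutes with $L_v$ and preserves the equations at the other points.

\emph{The equation at $\xi$.} Consider the Dunkl operators
\[
T_a=\partial_a+k\sum_{b\ne a}\frac{1-\pi_{ab}}{y_a-y_b},
\]
where $\pi_{ab}$ exchanges $y_a$ and $y_b$. They commute \cite{Dun}, they are permuted by the symmetric group, and $\sum_aT_a=\sum_a\partial_a$. As $G$ is symmetric, \eqref{eq:G} reads $T_a^2G=k\T(y_a)G$. Write $T_I=\prod_{a\in I}T_a$. For $I\subset\{2,\ldots,s\}$ we claim that
\begin{equation}\label{eq:divided}
T_I\big(\T(y_1)G\big)=\sum_{J\subset I}(-k)^{|J|}\,|J|!\ \T[y_1,y_J]\,T_{I\setminus J}G,
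\end{equation}
where $\T[y_1,y_J]$ is the divided difference of $\T$ at $y_1$ and the $y_a$, $a\in J$. To see this, apply a further $T_c$ to one term. The function $T_{I\setminus J}G$ is invariant under $\pi_{bc}$ for each of the $|J|+1$ indices $b\in\{1\}\cup J$, and each such $b$ contributes $-k\T[y_1,y_J,y_c]T_{I\setminus J}G$. The claim follows by induction.

Let $g_r$ be the restriction of $T_1\cdots T_rG/r!$ to the diagonal, for $0\le r\le s$. Applying $\sum_aT_a$ and using symmetry gives
\[
\partial_\xi g_r=(s-r)(r+1)\,g_{r+1}+\frac{1}{(r-1)!}\,T_1^2T_2\cdots T_rG\,\Big|_{\mathrm{diagonal}},
\]
where the last term is absent for $r=0$ and the first for $r=s$. On the diagonal, $\T[y_1,y_J]$ equals the operator $\cL_{-|J|-2}$ based at $\xi$. Inserting \eqref{eq:divided} and shifting the index, we obtain
\[
r(s+1-r)\,g_r=\sum_{m=1}^r(-k)^{m-1}\cL_{-m}\,g_{r-m},\qquad 1\le r\le s+1,
\]
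with left side zero for $r=s+1$. This is the recursion of \cite{BDIZ}. Solving it for $g_1,\ldots,g_s$ and substituting in the last equation gives exactly $\mathcal D g_0=0$, with $\mathcal D$ as in \eqref{eq:BSA}.

\emph{Injectivity.} Suppose that $G\ne0$ but $g_0=0$. Expand $G$ in the differences between the $y_a$ and their mean. For suitable values of the mean and of the other variables, the lowest term is a non-zero symmetric, translation invariant polynomial $P(y_1,\ldots,y_s)$, homogeneous of degree $e\ge1$. The lowest order part of \eqref{eq:G} is $T_1^2P=0$.

Let $m\ge1$ be the degree of $P$ in $y_1$. By symmetry, $e-m\le(s-1)m$. Expand $T_1^2P$ for large $y_1$, using $\sum_{b\ne1}\partial_bP=-\partial_1P$. The coefficient of $y_1^{m-2}$ is the leading coefficient of $P$ multiplied by
\[
m(m-1)+k\big(sm-(e-m)\big).
\]
This number has positive real part, a contradiction.
\end{proof}

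For $\vs=(n)$ the space $\K_\vs$ consists of constants. Hence
\begin{equation}\label{eq:kernel}
\bigcap_j\ker\big(\Lambda_j\colon\K_n\to\K_{n-2}\big)=\C\,\Delta^{k/2},\qquad\text{and}\qquad \Delta^{k/2}\in\Sol_n\iff h(n)=0 .
\end{equation}

\subsection{Counting solutions}

We need one existence result, \cite[Theorem~4.1]{KP16}. For irrational $\kappa\in(0,8)$ there are linearly independent $\Z_\alpha\in\Sol_{2N}$, $\alpha\in\DP_N$, such that $(x_{j+1}-x_j)^{2h(1)}\Z_\alpha\to0$ as $x_j$ and $x_{j+1}$ collide, unless $\alpha$ has an up-wedge at $j$.

\begin{prop}\label{prop:count}
For all $k\in\C$, the space $\K_\vs$ has dimension $\mu(\vs)$, and it has a basis which is entire in $k$. The characteristic polynomial of $E$ on $\K_\vs$ is $\prod_\lambda(X-h(\lambda))^{m_\lambda(\vs)}$, and $\dim\Sol_\vs\ge\#\DP_\vs$. For $\re k>0$, the map $\fus\colon\K^\reg_\vs\to\K_\vs$ is bijective.
\end{prop}
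\begin{proof}
First let $\kappa\in(0,8)$ be irrational, and take the $m_\lambda(\vs)$ functions $\Z_\alpha$ with $\alpha\in\DP_{(\vs,\lambda)}$. For $\lambda=0$ they lie in $\K_\vs^\reg\cap\Sol_{|\vs|}$, and their fusions lie in $\Sol_\vs$.

For $\lambda>0$, fuse only the last $\lambda$ variables, to a point $x$. By M\"obius covariance the result is $x^{-2h(\lambda)}$ times a function holomorphic in $1/x$ at $0$, and its value $H$ at $1/x=0$ determines it. In the operators $\cL_{-m}$ with $m\ge2$, and in $L_1$, the terms involving $x$ vanish in this limit. So $H\in\K_{|\vs|}$, and homogeneity gives $EH=h(\lambda)H$. The relations $b_iH=AH$ for inner $i$ are inherited from $\Z_\alpha$. Since $A\neq-A^{-3}$, Lemma~\ref{lem:flux}(a) gives $H\in\K^\reg_\vs$.

The numbers $h(\lambda)$ are distinct, so we have found $\mu(\vs)$ independent elements of $\K_\vs^\reg$. As $\fus$ is injective and $\dim\K_\vs\le\mu(\vs)$, the pointwise assertions follow for these $\kappa$.

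In particular, the first order system of Lemma~\ref{lem:system} has a full set of solutions for these $\kappa$, so it is flat. Its curvature is polynomial in $k$, so it is flat for all $k$. The solutions with fixed initial values at a base point are entire in $k$. By the identity theorem, they remain of the form $(\partial^{\mathbf b}F)$ with $F\in\K_\vs$, and the formula for the characteristic polynomial persists.

Finally, $\Sol_\vs$ and $\K_\vs^\reg$ are kernels of holomorphic families of linear maps. The vanishing of minors persists under analytic continuation. So $\dim\Sol_\vs\ge m_0(\vs)$ for all $k$, and $\dim\K^\reg_\vs\ge\mu(\vs)$ for $\re k>0$. Thus $\fus$ is onto.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dim} for non-exceptional $\kappa$]
For $\lambda>0$, we have $h(\lambda)=0$ only if $\kappa=2\lambda+4$. Suppose that this happens for no $\lambda>0$ of the parity of $|\vs|$. Then $\dim\Sol_\vs\le\dim\ker E\le m_0(\vs)$, so equality holds. Also $\delta=0$, by definition or by parity. The remaining cases are in Section~\ref{sec:exceptional}.
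\end{proof}

For unit valences, direct calculation gives $[\mathcal D_j,Q]=4x_j\mathcal D_j+3kL_1$, $[L_1,Q]=2E$ and $[E,Q]=Q$. So $Q$ maps $\ker E\subset\K_n$ into the eigenspace $\ker(E-1)\subset\K_n$. By Lemma~\ref{lem:flux}(a) it preserves regularity there. Since $\fus$ is bijective and commutes with $E$ and $Q$, it restricts to an isomorphism
\begin{equation}\label{eq:fusS}
\fus\colon\ \K_\vs^\reg\cap\Sol_{|\vs|}\ \longrightarrow\ \Sol_\vs .
\end{equation}

\subsection{Temperley--Lieb relations}

The next lemma says that $\Lambda_j$ is a cap, and that the monodromy obeys Kauffman's skein relation.

\begin{lem}\label{lem:TL}
The map $\Lambda_j\colon\K_n\to\K_{n-2}$ is onto. There are unique maps $C_j\colon\K_{n-2}\to\K_n$, holomorphic in $k$, with $b_j=A+A^{-1}C_j\Lambda_j$. They satisfy
\[
\Lambda_jC_j=-[2],\qquad\Lambda_jC_{j+1}=\Lambda_{j+1}C_j=\mathrm{id},
\]
and maps attached to disjoint pairs of points commute, up to relabeling. The maps $\Lambda_j$ and $C_j$ commute with $E$, and with $Q$ on $\ker E$.
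\end{lem}
\begin{proof}
By Proposition~\ref{prop:count}, $\ker\Lambda_j$ has dimension $\mu(1,\ldots,1,2,1,\ldots,1)=\dim\K_n-\dim\K_{n-2}$. So $\Lambda_j$ is onto. As $b_j-A$ vanishes on $\ker\Lambda_j$, it factors through $\Lambda_j$, and this defines $C_j$. Lemma~\ref{lem:flux}(a) gives $\Lambda_jC_j=-A^2-A^{-2}=-[2]$, and hence $b_j^{-1}=A^{-1}+AC_j\Lambda_j$. It suffices to prove the other diagrammatic relations for irrational $k>1/2$.

Carry the point $x_j$ past the colliding pair $x_{j+1},x_{j+2}$, on either side. Since $\Lambda_{j+1}F$ does not depend on the position of the pair, we get $\Lambda_jb_{j+1}^{\pm1}b_j^{\pm1}=\Lambda_{j+1}$. Put $X=(1-\Lambda_{j+1}C_j)\Lambda_j$ and $Y=(1-\Lambda_jC_{j+1})\Lambda_{j+1}$. Expanding $\Lambda_jb_{j+1}^{\pm1}=\Lambda_{j+1}b_j^{\mp1}$ gives $A^{\pm1}X=A^{\mp1}Y$ for both signs. So $X=Y=0$, and surjectivity gives the two identities.

For disjoint pairs $i$ and $j$, the map $b_i$ commutes with $b_j$ and with $\Lambda_j$. It is diagonalizable, with eigenvalues $A$ and $-A^{-3}$. Take a joint eigenvector $F$ of $b_i$ and $b_j$. If one eigenvalue is $A$, then both compositions of $\Lambda_i$ and $\Lambda_j$ kill $F$. Otherwise, multiply $F$ by the two gaps raised to the power $2h(1)$. The product is single-valued, and by Lemma~\ref{lem:flux}(c) and Hartogs' theorem it is holomorphic where the gaps vanish. So the two limits commute. The relations involving $C_i$ and $C_j$ follow from $C_j\Lambda_j=A(b_j-A)$ and surjectivity.

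The operators $E$ and $Q$ commute with $b_j$ and $\Lambda_j$. Hence $E$ commutes with $C_j$. If $E\hat F=0$ and $n\geq3$, then $\hat F=\Lambda_jF$ with $F=C_{j\pm1}\hat F\in\ker E$. Therefore $QC_j\hat F=C_j\Lambda_jQF=C_jQ\hat F$. For $n=2$ both sides vanish, because $\ker E$ is spanned by $(x_2-x_1)^{-2h(1)}$.
\end{proof}

\section{Change of basis between fused conformal blocks and pure partition functions}\label{sec:change}

We now construct the two bases. Let $\kappa>0$ and $|\vs|=2N$. For $\kappa\ne8$, put
\[
\ell_j=\frac{\Lambda_j}{1-2k},\qquad c_j=(1-2k)\,C_j .
\]
These maps satisfy the relations of Lemma~\ref{lem:TL}. For $\kappa<8$, Lemma~\ref{lem:flux}(c) shows that $\ell_jF$ is the usual limit of $(x_{j+1}-x_j)^{2h(1)}F$. For $\kappa>8$ it is the analytic continuation of that limit.

\subsection{Fused pure partition functions}

\begin{thm}\label{thm:pure}
Let $\kappa>0$ and $\kappa\notin\{8,12,\ldots,4N+4\}$. There is a unique family $\Z_\alpha\in\Sol_{2M}$, for $\alpha\in\DP_M$ and $M\le N$, with $\Z_{(0)}=1$ and
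\begin{equation}\label{eq:ZASY}
\ell_j\Z_\alpha=\begin{cases}\Z_{\hat\alpha}&\text{if $\alpha$ has an up-wedge at $j$,}\\0&\text{otherwise.}\end{cases}
\end{equation}
For every $\vs$ with $|\vs|=2N$, the functions $\Z^\vs_\alpha=\fus\Z_\alpha$, $\alpha\in\DP_\vs$, form a basis of $\Sol_\vs$ and are analytic in $\kappa$. They are strictly positive when $\kappa\in(0,8)$. For $\kappa\in\{12,16,\ldots,4N+4\}$, no family satisfying \eqref{eq:ZASY} with $\Z_{(0)}=1$ exists.
\end{thm}
\begin{proof}
We use dual functionals, as in \cite{FK}. For $\alpha\in\DP_M$, remove up-wedges one at a time and compose the corresponding $\ell_j$. By Lemma~\ref{lem:TL}, the resulting functional $\ell_\alpha$ on $\Sol_{2M}$ does not depend on the order of removals. For $1\le M\le N$ we have $h(2M)\ne0$, so by \eqref{eq:kernel} the $\ell_j$ have no common kernel in $\Sol_{2M}$. This gives uniqueness. By induction on $M$, it also shows that the $\ell_\alpha$ have no common kernel. As $\dim\Sol_{2M}=\#\DP_M$, they form a basis of the dual space. Let $(\Z_\alpha)$ be the dual basis. It satisfies \eqref{eq:ZASY}, and it is analytic in $\kappa$ because $\Sol_{2M}$ has constant dimension nearby.

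By \eqref{eq:ZASY}, the $\Z_\alpha$ with $\alpha\in\DP_\vs$ span $\K^\reg_\vs\cap\Sol_{2N}$. By \eqref{eq:fusS}, their fusions form a basis of $\Sol_\vs$.

Let $\kappa\in(0,8)$. A positive family satisfying \eqref{eq:ZASY} exists \cite{FLPW}, so $\Z_\alpha>0$ by uniqueness. The function $G$ of Proposition~\ref{prop:fusion} is then non-negative at real points. Suppose that it vanishes at a collapsed configuration. Its lowest Taylor term there is a homogeneous polynomial $P\ge0$ of degree $e\ge1$. Sum the equations \eqref{eq:G} over all $2N$ variables and take the lowest order part. This gives $\operatorname{div}(\omega\nabla P)=0$, where $\omega=\prod_J|\Delta_J|^{2k}$. The divergence theorem on the unit ball yields $e\int_{\text{sphere}}\omega P=0$. Hence $P=0$, a contradiction.

Finally, let $\kappa=4M+4$ with $2\le M\le N$. By Theorem~\ref{thm:dim}, whose proof does not use the present theorem, $\dim\Sol_{2M}=\#\DP_M$. A family \eqref{eq:ZASY} would thus be a basis dual to the $\ell_\alpha$. But every $\ell_\alpha$ kills $\Delta^{k/2}\in\Sol_{2M}$.
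\end{proof}

\subsection{The change of basis result}

A conformal block is a solution with a single intermediate representation at each stage. To make this precise, let $\alpha\in\DP_\vs$ and $\sigma_m=\alpha(t_m)$. We say that $F\in\Sol_\vs$ is \emph{of type $\alpha$} if, for all $m$ and all $0<x_1<\cdots<x_n$, the function
\begin{equation}\label{eq:type}
\varepsilon\ \longmapsto\ \varepsilon^{h(s_1)+\cdots+h(s_m)-h(\sigma_m)}\,F(\varepsilon x_1,\ldots,\varepsilon x_m,x_{m+1},\ldots,x_n)
\end{equation}
extends holomorphically to $\varepsilon=0$.

\begin{thm}\label{thm:change}
Let $\kappa>0$ be irrational. For each $\alpha\in\DP_\vs$, the solutions of type $\alpha$ form a one-dimensional space. It contains a unique function $\U^\vs_\alpha$ with coefficient one on $\Z^\vs_\alpha$. These functions form a basis of $\Sol_\vs$, and
\begin{equation}\label{eq:change}
\U^\vs_\alpha=\sum_{\gamma\in\DP_\vs}\M^\vs_{\alpha,\gamma}\,\Z^\vs_\gamma,\qquad\qquad
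\Z^\vs_\alpha=\sum_{\gamma\in\DP_\vs}\M^{-1}_{\alpha,\gamma}\,\U^\vs_\gamma,
\end{equation}
with the coefficients \eqref{eq:Mfused} and \eqref{eq:Minv}. For unit valences, they are the unique solutions $\U_\alpha$ with $\U_{(0)}=1$ and
\begin{equation}\label{eq:UASY}
\ell_j\U_\alpha=\begin{cases}0&\text{if $\alpha$ has a slope at $j$,}\\
\U_{\hat\alpha}&\text{if $\alpha$ has an up-wedge at $j$,}\\
-w(\alpha(j-1))\,\U_{\hat\alpha}&\text{if $\alpha$ has a down-wedge at $j$.}\end{cases}
\end{equation}
\end{thm}

\begin{rem}
For $\kappa<8$, condition \eqref{eq:UASY} is the definition of conformal block functions in \cite{KKP}, so Theorem~\ref{thm:change} contains the main theorem of that article. The second formula in \eqref{eq:change} says that the inverse of $\M^\vs$ is a principal submatrix of $\M^{-1}$. Related triangular bases for valenced link states appear in \cite{FP}.
\end{rem}

\begin{proof}[Proof of Theorem~\ref{thm:change}]
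\emph{Unit valences.} Define $\U_\alpha=\sum_\beta\M_{\alpha,\beta}\Z_\beta$. As in \cite{KKP}, \eqref{eq:UASY} follows from \eqref{eq:Mrec} and \eqref{eq:ZASY}. Uniqueness follows from \eqref{eq:kernel}. We record two consequences of \eqref{eq:UASY}.

First, $\sum_\beta a_\beta\U_\beta$ is killed by $\ell_j$ if and only if
\begin{equation}\label{eq:flip}
a_\beta=w(\beta(j-1))\,a_{\beta'}\qquad\text{for all $\beta$ with an up-wedge at $j$.}
\end{equation}
Here $\beta'$ is $\beta$ with this wedge flipped down, and the right side is zero if $\beta(j-1)=0$.

Second, let $\gamma^\wedge$ and $\gamma^\vee$ be obtained from a Dyck path $\gamma$ by inserting an up-wedge or a down-wedge at $j$, and let $a=\gamma(j-1)$. Then
\begin{equation}\label{eq:cup}
c_j\U_\gamma=\U_{\gamma^\vee}-\frac{[a+2]}{[a+1]}\,\U_{\gamma^\wedge},
\end{equation}
with the first term omitted if $a=0$. By \eqref{eq:kernel}, it suffices to compare the images of the two sides under each $\ell_i$. For $i=j$ both are $-[2]\,\U_\gamma$, since $[a]+[a+2]=[2][a+1]$. For $i=j\pm1$, one of the two paths has a slope at $i$, and the other term gives $\U_\gamma$. For the remaining $i$, use Lemma~\ref{lem:TL} and induction on the length. It follows that $b_j=A+A^{-1}c_j\ell_j$ maps $\U_\alpha$ to a combination of functions $\U_\beta$ with $\beta=\alpha$ away from $j$.

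\emph{Full twists.} On $\Sol_\vs$, let $\theta_m$ be the analytic continuation $\varepsilon\mapsto e^{2\pi\ii}\varepsilon$ of the first $m$ points as in \eqref{eq:type}, multiplied by $e^{2\pi\ii(h(s_1)+\cdots+h(s_m))}$. For unit valences, $\theta_m$ is $e^{2\pi\ii mh(1)}$ times a product of $m(m-1)$ factors $b_j$ with $j<m$. Moreover, $\ell_j\theta_m=\theta_{m-2}\ell_j$ for $j<m$, because the colliding pair makes a full turn and $(-A^{-3})^2=e^{-4\pi\ii h(1)}$. We claim that
\begin{equation}\label{eq:twist}
\theta_m\U_\alpha=e^{2\pi\ii h(\alpha(m))}\,\U_\alpha .
\end{equation}
If $\alpha(m)=m$, then $b_j\U_\alpha=A\U_\alpha$ for $j<m$, and \eqref{eq:twist} follows from \eqref{eq:hs}. Otherwise, the difference of the two sides is a combination $\sum a_\beta\U_\beta$ over paths with $\beta(m)=\alpha(m)<m$. By induction on the length, it is killed by all $\ell_j$ with $j<m$. Each such $\beta$ has an up-wedge at some $j<m$. Flipping these wedges down repeatedly, we reach one with $\beta(j-1)=0$. So \eqref{eq:flip} forces $a_\beta=0$, which proves \eqref{eq:twist}.

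\emph{Fusion.} For $\alpha\in\DP_\vs$, put
\[
\widetilde\U_\alpha=\sum_{\beta\sim\alpha}\Pi_{\alpha,\beta}\,\U_\beta,\qquad \U^\vs_\alpha=\fus\,\widetilde\U_\alpha .
\]
The coefficients $\Pi_{\alpha,\beta}$ satisfy \eqref{eq:flip} at all inner indices, so the fusion is defined. For $\gamma\in\DP_\vs$, the coefficient of $\U_\gamma$ in $\widetilde\U_\alpha$ is one if $\gamma=\alpha$ and zero otherwise. Hence the $\widetilde\U_\alpha$ are independent, and they form a basis of $\K_\vs^\reg\cap\Sol_{2N}$. Expanding $\widetilde\U_\alpha$ in the $\Z_\gamma$ gives the first formula in \eqref{eq:change}. Reading off the coefficients of $\U_\gamma$, $\gamma\in\DP_\vs$, in $\Z_\alpha=\sum_\beta\M^{-1}_{\alpha,\beta}\U_\beta$ gives the second.

\emph{Type.} By \eqref{eq:hs} we have $\fus\,\theta_{t_m}=\theta_m\fus$. So \eqref{eq:twist} gives $\theta_m\U^\vs_\alpha=e^{2\pi\ii h(\sigma_m)}\U^\vs_\alpha$. Since $\kappa$ is irrational, the numbers $h(\lambda)$ are distinct modulo integers. The joint eigenspaces of the $\theta_m$ are therefore the lines $\C\,\U^\vs_\alpha$, and any solution of type $\alpha$ is a multiple of $\U^\vs_\alpha$.

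Conversely, for $F=\U^\vs_\alpha$ the function \eqref{eq:type} is single-valued, and by \eqref{eq:gronwall} it is meromorphic at $0$. Thus
\[
F(\xi+\varepsilon u_1,\ldots,\xi+\varepsilon u_m,x_{m+1},\ldots,x_n)=\varepsilon^{\nu-h(s_1)-\cdots-h(s_m)}\big(F_0+O(\varepsilon)\big),
\]
with $F_0\not\equiv0$ and $\nu-h(\sigma_m)$ an integer. Take the leading order in $\varepsilon$ of the equations $\mathcal D_jF=0$ for $j\le m$, and of the identities $\sum\partial_{u_i}=\varepsilon\partial_\xi$ and $\sum u_i\partial_{u_i}=\varepsilon\partial_\varepsilon$. This shows that $F_0$, as a function of $u$, lies in $\K_{(s_1,\ldots,s_m)}$ and satisfies $EF_0=\nu F_0$. By Proposition~\ref{prop:count}, $\nu=h(\lambda)$ for some $\lambda$. Hence $\nu=h(\sigma_m)$, and $F$ is of type $\alpha$.
\end{proof}

\subsection{Rational values of $\kappa$}

The first formula in \eqref{eq:change} continues $\U^\vs_\alpha$ meromorphically in $\kappa$.

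\begin{thm}\label{thm:poles}
Let $\kappa_0>0$ be rational, $\kappa_0\notin\{8,12,\ldots,4N+4\}$, and let $p$ be the denominator of $4/\kappa_0$. The order of the pole of $\U_\alpha^\vs$ at $\kappa_0$ is the largest order of a pole in row $\alpha$ of $\M^\vs$. There is no pole if $p=1$ or if $\alpha$ is $p$-admissible.

For unit valences and $p\ge2$, the order equals the number of dips of $\alpha$. In particular, all $\U_\alpha$ with $\alpha\in\DP_N$ are regular at $\kappa_0$ if and only if $p=1$ or $N<p$.
\end{thm}
\begin{proof}
By Theorem~\ref{thm:pure}, the $\Z^\vs_\gamma$ are analytic and linearly independent at $\kappa_0$. This gives the first claim. If $p=1$, then $[m]=\pm m$ and no weight has a pole. If $\alpha$ is $p$-admissible, then all $\beta\sim\alpha$ stay at heights at most $p-2$, so all weights in \eqref{eq:Mfused} are finite. The formula for unit valences is Lemma~\ref{lem:dips}. A shortest Dyck path with a dip rises to height $p-1$, makes one down-wedge, and descends. It has $2p$ steps, and it can be prolonged to any greater even length.
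\end{proof}

\section{The exceptional values by a quantum group method}\label{sec:exceptional}

It remains to prove Theorem~\ref{thm:dim} when $\kappa=2\lambda+4$, with $\lambda$ a positive integer of the parity of $|\vs|$. Put $p=\lambda+2$ if $\lambda$ is odd and $p=\lambda/2+1$ if $\lambda$ is even. Then $\kappa=2p$ or $\kappa=4p$, respectively. In both cases $k$ has denominator $p$, the number $\lambda+1$ is a wall, and
\[
h(\nu)=\nu(\nu-\lambda)/\kappa .
\]
We identify the spaces $\Sol_n$, for $n$ of the parity of $\lambda$, together with the maps $\Lambda_j$. We then apply \eqref{eq:fusS}. Minimal models and quantum groups at roots of unity are known to govern these central charges, see for example \cite{GN,MS}, but we use no results on vertex operator algebras.

\subsection{Upper bounds}

Let $\LP_\nu(n)$ be the standard Temperley--Lieb module with loop weight $-[2]$, spanned by link patterns with $n$ points and $\nu$ defects. Write $m_\nu$ for its dimension, which is $m_\nu(1,\ldots,1)$, and $r_\nu$ for the rank of its Gram form. Since $\lambda+1$ is a wall, the radical of $\LP_\lambda(n)$ is isomorphic to $\LP_{\lambda+2}(n)$ modulo its radical \cite{GW,RSA}. Thus
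\begin{equation}\label{eq:ranks}
r_\lambda+r_{\lambda+2}=m_\lambda .
\end{equation}
By Lemma~\ref{lem:TL}, diagrams act on the family $(\K_n)$, with $\Lambda_j$ as caps and $C_j$ as cups. We call $n$ the degree.

\begin{lem}\label{lem:rank}
Let $0\neq F\in\K_\nu$ be killed by all $\Lambda_j$. The map $\LP_\nu(n)\to\K_n$ which applies link patterns to $F$ commutes with caps, and its kernel lies in the radical. Consequently, suppose that a linear map from a subfamily of $(\K_n)$ stable under caps and cups to $(\K_n)$ commutes with them, vanishes in degrees below $\nu$, and is non-zero in degree $\nu$. Then its rank in degree $n$ is at least $r_\nu$.
\end{lem}
\begin{proof}
A cap which joins two defects gives zero on both sides. Applying one link pattern to $F$, and then the mirror image of another, gives their Gram pairing times $F$. This proves the first claim. For the second, take for $F$ a non-zero value of the map in degree $\nu$.
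\end{proof}

Apply the lemma to $Q$ on $\ker E$. Its values lie in $\ker(E-1)$, and $h(\nu)=1$ only for $\nu=\lambda+2$. So it vanishes in degrees below $\lambda+2$. For valences $(\lambda+1,1)$, the operator $E$ has the eigenvalue $h(\lambda)=0$. The eigenfunction must be $F=(x_2-x_1)^{-h(\lambda+1)-h(1)}$, and
\[
QF=\big(h(1)-h(\lambda+1)\big)(x_2-x_1)F\ne0 .
\]
Lifting $F$ by $\fus^{-1}$ shows that $Q$ is non-zero on $\ker E$ in degree $\lambda+2$. Therefore
\begin{equation}\label{eq:Qbound}
\dim\Sol_n\le\dim\ker E|_{\K_n}-r_{\lambda+2}.
\end{equation}

\subsection{The case $\kappa=2p$}

Here $n$ is odd and $\dim\ker E\le m_\lambda$. So $\dim\Sol_n\le r_\lambda$, by \eqref{eq:ranks} and \eqref{eq:Qbound}. On the other hand, $\Delta^{k/2}\in\Sol_\lambda$ by \eqref{eq:kernel}, and Lemma~\ref{lem:rank} gives a map $\LP_\lambda(n)\to\Sol_n$ of rank at least $r_\lambda$. Hence $\Sol_n$ is $\LP_{p-2}(n)$ modulo its radical, compatibly with caps.

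We recall the semisimple quotient of the Temperley--Lieb category \cite{GW}, \cite[Chapter~XII]{Tur}. Its simple objects are $X_0,\ldots,X_{p-2}$, with multiplicities in tensor products given by the numbers $v_p$. The space $\Hom(X_\nu,X_1^{\otimes n})$ is $\LP_\nu(n)$ modulo its radical. The common kernel of the caps on $X_1^{\otimes s}$ is $X_s$, where $X_s=0$ for $s>p-2$. By \eqref{eq:fusS},
\[
\dim\Sol_\vs=\dim\Hom\big(X_{p-2},X_{s_1}\otimes\cdots\otimes X_{s_n}\big)=v_p(s_1,\ldots,s_n,p-2).
\]
Since $|\vs|$ is odd, $\DP_\vs$ is empty, and this is the asserted formula.

\subsection{The case $\kappa=4p$}

Here $n$ is even and $\lambda=2p-2$. The generalized kernel of $E$ on $\K_n$ has dimension $m_0+m_\lambda$. In degrees below $\lambda$ it equals $\Sol_n$, since $\dim\Sol_n\geq m_0$, and so $E$ vanishes on it. For valences $(p-1,p-1)$, the eigenvalue $0$ has algebraic multiplicity two. But translation invariance and homogeneity determine a function of two variables up to a scalar. So, after lifting by $\fus^{-1}$, the operator $E$ is non-zero on its generalized kernel in degree $\lambda$.

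Lemma~\ref{lem:rank} now gives $\dim\ker E\le m_0+m_\lambda-r_\lambda$. Together with \eqref{eq:ranks}, \eqref{eq:Qbound} and Proposition~\ref{prop:count}, this proves
\[
\dim\Sol_n=m_0 .
\]

To pass to higher valences, we use finite-dimensional type one modules of Lusztig's quantum group $U_q(\mathfrak{sl}_2)$ at $q=e^{\ii\pi/p}$. Let $\W_\nu$ be the Weyl module of highest weight $\nu$, so that $\W_0=\C$. We need the following standard facts \cite{And,AP,AT,DPS}.
\begin{enumerate}
\item[(i)] $\LP_0(n)=\Hom(\C,\W_1^{\otimes n})$, compatibly with caps. The common kernel of the caps on $\W_1^{\otimes s}$ is $\W_s$.
\item[(ii)] $\Hom(\C,\W_\nu)$ is one-dimensional for $\nu\in\{0,2p-2\}$, and zero otherwise.
\item[(iii)] Projective modules are tilting and form a tensor ideal. If $\nu$ is a wall, then $\W_\nu$ is projective. Otherwise there is an exact sequence $0\to\W_{\nu^+}\to P\to\W_\nu\to0$ with $P$ projective, where $\nu^+$ is the reflection of $\nu$ in the nearest wall above it.
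\item[(iv)] If all $\nu_j\le p-2$, then $\bigotimes_j\W_{\nu_j}$ is a direct sum of a projective module and of modules $\W_\nu$ with $\nu\le p-2$. The summand $\W_0$ occurs $v_p(\nu_1,\ldots,\nu_n)$ times.
\end{enumerate}

\begin{lem}
The map $\Psi\colon\LP_0(n)\to\Sol_n$ which applies link patterns to $1\in\Sol_0$ is an isomorphism.
\end{lem}
\begin{proof}
First let $n=2p-2$. The spaces $\Sol_n$ have constant dimension near $k=1/p$, so they have a holomorphic basis there. The Gram matrix of $\LP_0(n)$ is the composition of $\Psi$ with the map $\Sol_n\to\LP_0(n)^*$ given by caps. By the meander determinant formula \cite{DGG}, its determinant is $\pm[p]$ times a product of powers of $[2],\ldots,[p-1]$. So it has a simple zero at $k=1/p$. The second map is singular there, since it kills $\Delta^{k/2}\in\Sol_n$. Hence $\Psi$ is invertible in this degree.

If $\Psi$ had a kernel, a non-zero element of the kernel of minimal degree $n>0$ would be killed by all caps. By (i) and (ii), this forces $n=2p-2$, which we have excluded. So $\Psi$ is injective, and the dimensions agree.
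\end{proof}

By this lemma, (i) and \eqref{eq:fusS}, we have
\[
\Sol_\vs\cong\Hom(\C,Y),\qquad Y=\W_{s_1}\otimes\cdots\otimes\W_{s_n}.
\]
For any module $X$, let $d(X)$ be $\dim\Hom(\C,X)$ minus the coefficient of $\W_0$ in the expansion of the character of $X$ in Weyl characters. Then $\dim\Sol_\vs=\#\DP_\vs+d(Y)$, and we must show that $d(Y)=\delta$.

The function $d$ is additive on direct sums and vanishes on tilting modules, in particular on projective ones. By (ii), $d(\W_\nu)$ equals one for $\nu=2p-2$ and zero otherwise. If some $s_j$ is a wall, then $Y$ is projective and $d(Y)=0=\delta$.

Otherwise, $s_j$ is obtained from a weight $\bar s_j\le p-2$ by $\lfloor s_j/p\rfloor$ reflections $\nu\mapsto\nu^+$. Let $\Omega X$ denote the kernel of a surjection from a projective module onto $X$. By Schanuel's lemma it is well defined up to projective summands. By (iii), and again up to such summands, $\Omega$ commutes with tensoring by a module and $\Omega\W_\nu=\W_{\nu^+}$. Hence $Y$ agrees up to projective summands with
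\[
\Omega^R\big(\W_{\bar s_1}\otimes\cdots\otimes\W_{\bar s_n}\big),\qquad R=\sum_j\lfloor s_j/p\rfloor .
\]
Now apply (iv). Reflecting a weight $\nu\le p-2$ upwards $R$ times gives $2p-2$ exactly when $R=1$ and $\nu=0$. So $d(Y)=v_p(\bar s_1,\ldots,\bar s_n)$ if $R=1$, and $d(Y)=0$ otherwise. The condition $R=1$ means that one valence $s_j$ lies in $[p,2p-2]$, with $\bar s_j=2p-2-s_j$, and that all the others are at most $p-2$. Thus $d(Y)=\delta$, and Theorem~\ref{thm:dim} is proved. \qed

\end{document}
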